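\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Four-dimensional Yang--Mills theory at weak coupling: Gaussian limit and asymptotic freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Eb}{\mathbb E}\newcommand{\Pb}{\mathbb P}\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}\newcommand{\Zb}{\mathbb Z}
\newcommand{\Bc}{\mathcal B}\newcommand{\Dc}{\mathcal D}\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}\newcommand{\Mc}{\mathcal M}\newcommand{\Nc}{\mathcal N}
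\newcommand{\Zc}{\mathcal Z}\newcommand{\gf}{\mathfrak g}\newcommand{\bb}{\mathfrak b}
\newcommand{\bF}{\mathbf F}\newcommand{\bff}{\mathbf f}\newcommand{\bH}{\mathbf H}
\newcommand{\ws}{\mathsf w}\newcommand{\cs}{\mathsf c}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ld}{Ld}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\err}{err}

\begin{document}

\begin{abstract}
We consider Wilson's $SU(N)$ lattice gauge theory in dimension four, for any $N\geq2$, on large tori and in infinite volume. At inverse coupling $\beta=\lambda^{-2}|\log\eps|$ with $\lambda$ small, we show that the curvature averaged over the scale $\eps^{-1}$ converges, after normalization, to the free Maxwell field with variance multiplied by $12\pi^2/(12\pi^2-11N\lambda^2)$. This is the running coupling predicted by Gross, Wilczek and Politzer. It follows that the correlation length is at least $e^{c\beta}$.

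The proof rests on a renormalization group map in which fluctuations are integrated out by a Langevin equation with truncated noise. Large fields are excluded by a reflection positivity argument that compares tori of different sizes, and the coefficient $11N/12\pi^2$ comes from an exact identity between determinants in a constant magnetic field.
\end{abstract}

\maketitle

\section{Introduction}
Deng and Shen \cite{DS26} proved a Gaussian limit theorem for the four-dimensional Anderson model with coupling $\lambda|\log\eps|^{-1/2}$. They presented this linear model as a first case in a theory of \emph{critical} problems, whose targets include Yang--Mills theory in dimension four. In this paper we prove the corresponding theorem for the non-abelian Yang--Mills measure.

\subsection{The main results}
Fix $N\geq2$. Let $G=SU(N)$, with Lie algebra $\gf$ and inner product $\langle X,Y\rangle=-\tr XY$. A \emph{connection} on $\Tb_n=(\Zb/n\Zb)^4$ assigns $U_{xy}=U_{yx}^{-1}\in G$ to each oriented edge. We write $U_\gamma$ for the product along a path, and $U_p$ for the product around a plaquette. Wilson's measure \cite{Wi74} is
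\begin{equation}\label{eq.wilson}
\mathrm d\Pb_n=\Zc_n^{-1}\exp\Big(-\beta\sum_p\operatorname{Re}\tr(1-U_p)\Big)\,\mathrm dU,
\end{equation}
where $\mathrm dU$ is the product of Haar probability measures. We take $n\in\Nc:=\{2\cdot3^j:j\geq1\}$. We also allow $n=\infty$, in which case $\Pb_\infty$ is any weak limit point of these measures at fixed $\beta$.

To smear a connection we use a block average of Ba{\l}aban's type \cite{Ba85}. For neighbors $x,x'$, choose uniformly a point $y\in3x+\{-1,0,1\}^4$, and then a shortest lattice path from $3x$ to $y$. Let $\gamma$ follow this path, go straight to $y+3(x'-x)$, and reach $3x'$ along the reversed translate of the first path. Let $\gamma_0$ go straight from $3x$ to $3x'$. Set
\begin{equation}\label{eq.block}
(\Bc U)_{xx'}:=\exp\big(\Eb_\gamma\log(U_\gamma U_{\gamma_0}^{-1})\big)\,U_{\gamma_0}
\end{equation}
if $\|U_\gamma U_{\gamma_0}^{-1}-1\|<1/N$ for all $\gamma$, and $(\Bc U)_{xx'}:=U_{\gamma_0}$ otherwise. This map commutes with gauge transformations and lattice symmetries. For $\eps=3^{-K}$, put $V=\Bc^KU$ in the axial gauge at the origin (see Section \ref{sec.not}), and define $F_\eps(p):=V_p-1$.

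The \emph{Maxwell field} $\bF$ is the centered Gaussian $\gf$-valued $2$-form on $\Rb^4$ whose covariance is the orthogonal projection $\Pi$ of $L^2$ onto the closure of the exact forms. For a plaquette $p$ of $\Zb^4$, let $\bF(p)$ be the flux of $\bF$ through $p+y$, averaged over $y\in[-\frac12,\frac12]^4$.

\begin{thm}\label{thm.main}
There is $\lambda_0=\lambda_0(N)>0$ with the following property. Let $\eps=3^{-K}\to0$ and $\beta\to\infty$, with $|\log\eps|/\beta\to\lambda^2$ and $0\leq\lambda\leq\lambda_0$. Let $n\in\Nc\cup\{\infty\}$ vary in any way subject to $n\geq\beta/\eps$. Then under $\Pb_n$, jointly for any finite set of plaquettes,
\begin{equation}\label{eq.main}
\sqrt\beta\,F_\eps(p)\xrightarrow{\ \mathrm{law}\ }\bigg(\frac{12\pi^2}{12\pi^2-11N\lambda^2}\bigg)^{1/2}\bF(p).
\end{equation}
\end{thm}

Define the \emph{mass gap} of $\Pb_\infty$ as the supremum of all $\mu\geq0$ such that, for any two bounded local gauge invariant observables, the covariance of the first with the translate of the second by $te_1$ is $O(e^{-\mu t})$ as $t\to\infty$.

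\begin{thm}\label{thm.gap}
There is $c=c(N)>0$ such that for all large $\beta$, the mass gap of every $\Pb_\infty$ is at most $e^{-c\beta}$.
\end{thm}

\begin{remark}
Put $\bb:=11N/12\pi^2$. Theorem \ref{thm.main} says that the inverse coupling seen at distance $\ell\leq e^{c\beta}$ is $\beta-\bb\log\ell+o(\beta)$. With $\beta=2/g^2$, this is the one-loop law of asymptotic freedom \cite{GW73,Po73}. In this range every power of $g^2\log\ell$ contributes to the limit.
\end{remark}
\begin{remark}
As in \cite{DS26}, we need $\lambda$ small. We expect \eqref{eq.main} for all $\lambda^2<1/\bb$, but do not prove this. Nor do we construct the interacting continuum theory or show that the mass gap is positive. Theorem \ref{thm.gap} has the conjectured exponential form, with a constant that is not sharp.
\end{remark}

\subsection{Critical field theories}
Gaussian limits with a renormalized variance are the typical outcome of logarithmically weak coupling at a critical dimension. For the planar stochastic heat equation this is due to Caravenna, Sun and Zygouras \cite{CSZ17}. For the four-dimensional Anderson model, the variance was found term by term by Gabriel and Rosati \cite{GR26}, and convergence was proved in \cite{DS26}. More recently, Ferdinand \cite{Fe26} constructed local solutions of the asymptotically free vector $\Phi^4_4$ equation with many components.

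For Yang--Mills theory, stochastic quantization has been carried out in the subcritical dimensions \cite{CCHS22,CCHS24}. In dimension four the closest earlier work is Ba{\l}aban's. He constructed small field effective actions and a recursion for the coupling \cite{Ba87,Ba88}, and proved ultraviolet stability \cite{Ba89}; see also \cite{MRS93}. His bounds reach much larger scales than ours. To our knowledge, however, they do not identify the law of any observable or the coefficient $\bb$, and they do not treat infinite volume states.

Gaussian limits are known for the abelian theory \cite{Dr87}, and for $SU(2)$ with a Higgs field when the coupling is a high power of $\eps$ \cite{Ch24}. Chatterjee also computed the leading term of the free energy \cite{Ch16}, and lists the divergence of the correlation length as $\beta\to\infty$ among the open problems in \cite{Ch19}. Some preprints announce a full solution of the existence and mass gap problem, for instance \cite{FS26}. We use nothing from them.

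\subsubsection{A comparison between two models}
The Anderson model is linear, and its Green's function is an explicit series in the noise, which \cite{DS26} controls up to order $|\log\eps|$. The measure \eqref{eq.wilson} has no such series, and no mass counterterm is available: gauge invariance has to cancel the quadratic divergences. One also needs to exclude configurations such as instantons, which lie far from every flat connection and cannot be deformed away. What the two problems share is that an error $e^{-c\beta}=\eps^{c/\lambda^2}$ per lattice site is negligible when $\lambda$ is small. In \cite{DS26} this allows the parametrix to be truncated, and we use it in a similar way.

\subsection{Ideas of the proof}
\subsubsection{Effective actions}
We integrate out one scale at a time. Block averages, constrained minimizers and analytic small field actions come from Ba{\l}aban \cite{Ba84,Ba85,Ba87} and Gaw\k{e}dzki--Kupiainen \cite{GK85}. Given the coarse field, the fluctuation field has a log-concave law. We sample it by a Langevin equation and use the synchronous coupling, as in \cite{FuS97}. If the noise is truncated, the solution depends holomorphically and almost locally on the coarse field, and the truncation costs only $e^{-c\beta}$ per site.

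\textbf{Observation 1:} at logarithmically weak coupling, estimates for an ordinary differential equation can replace the cluster expansion.

\subsubsection{Large fields}
On a torus with boundedly many blocks, a large block field is unlikely because its energy exceeds the available entropy. Reflection positivity \cite{FILS78,OS78} transfers this to larger tori, but takes a sixteenth root of the probability, a loss which cannot be iterated. However, one large plaquette forces many moderately large plaquettes on the previous scale, and this gains a higher power than was lost.

\textbf{Observation 2:} small field estimates and reflection positivity together control large fields, and even the infinite volume state.

\subsubsection{The coefficient}
The change of $\beta$ in one step is a one-loop determinant, which depends on the whole effective action. We evaluate it in a constant abelian field, which is a critical point of every action in our class. At a critical point the one-loop weight is independent of gauge and coordinates, a principle familiar in physics \cite{Ka74}. The logarithmic part can then be read off from Landau levels, as in Nielsen's explanation of asymptotic freedom \cite{Ni81}.

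\textbf{Observation 3:} the non-universal part of the change of $\beta$ is a telescoping difference.

\subsection*{Concerning AI usage}
This paper was written by an AI system. It has not been refereed or formally verified.

\section{Notations and preliminaries}
\subsection{Relevant notations}\label{sec.not}
For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm. We extend $\langle\cdot,\cdot\rangle$ bilinearly to $\gf^c=\mathfrak{sl}(N,\mathbb C)$. Connections with values in $G$ are called \emph{real}, and those with values in $SL(N,\mathbb C)$ \emph{complex}. Gauge transformations act by $U^g_{xy}=g_xU_{xy}g_y^{-1}$. On $\Zb^4$ we use the sup norm, with balls $B_r(x)$ and $B_r=B_r(0)$. The translation $\tau_x$ moves $x$ to the origin. Fields on a torus are identified with periodic fields.

Let $[U]_X$ be the maximum of $\|U_p-1\|$ over the plaquettes in $X$, with any base point and orientation. We omit $X$ if it is the whole lattice. For a $1$-form $a$ with values in $\gf$ or $\gf^c$, let $da(p)$ be its sum around $p$, and $da(x)$ the list of the six values with lowest corner $x$. Put $\|da\|_X=\max_{p\subset X}\|da(p)\|$ and $|da|_2^2=\sum_p|da(p)|^2$. A function of $a$ is \emph{gauge invariant} if it depends only on $da$.

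Join $x$ to every other site by changing the coordinates in the order $1,2,3,4$. The \emph{axial gauge at $x$} is the gauge, with $g_x=1$, in which all edges of this tree are trivial. In the axial gauge at $0$, real connections and $1$-forms satisfy
\begin{equation}\label{eq.axial}
\|U_e-1\|\leq Cr[U]_{B_r},\qquad\|a_e\|\leq Cr\|da\|_{B_r}\qquad(e\subset B_r).
\end{equation}

We use three parameters: a power $L\geq10^4$ of $3$, an integer $R$, and $\delta>0$. They are chosen so that $L\ll R\ll\delta^{-1}\ll\beta$, each sufficiently large in terms of the previous ones. We set
\[\eta:=e^{-\sqrt R/2}.\]
Constants $C,c,\kappa$ depend only on $N$, while $C_L,c_L$ may also depend on $L$. We write $A\lesssim B$, or $A=O_*(B)$, if $|A|\leq C_LR^CB$. In Sections \ref{sec.mainest}, \ref{sec.reduce} and \ref{sec.loop}, and in bounds of the form $O(1/\beta)$, constants may depend on $L,R,\delta$.

\subsection{The linear theory}
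Let $M=3^j$ and $\Bc_M:=\Bc^j$. The \emph{$M$-block} of $x$ is $\{y:|y-Mx|<M/2\}$. Let $(P_Ma)_{xx'}$ be the sum of $a$ along the segment from $y$ to $y+M(x'-x)$, averaged over $y$ in the block of $x$. Then $P_MP_{M'}=P_{MM'}$. By induction from \eqref{eq.block}, $(\Bc_MU)_{xx'}$ depends only on edges within the union of the two blocks, it is holomorphic near $U=1$, and
\begin{equation}\label{eq.lin}
\Bc_M(e^a)=\exp\big(P_Ma+d\varphi+O(a^2)\big).
\end{equation}
Here $\varphi(x)$ is linear in the values of $a$ inside the block of $x$. The error term is absent if $a$ is diagonal and $da$ is small. Moreover
\begin{equation}\label{eq.weights}
dP_Ma(p)=\sum_{p'}w_M(p,p')\,da(p'),\qquad0\leq w_M\leq M^{-2},\qquad\sum_{p'}w_M(p,p')=M^2,
\end{equation}
where $p'$ is parallel to $p$ and lies in the union of the blocks of its four corners. Passing to an axial gauge on these blocks, we get for real $U$ with $[U]\leq\delta$ that
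\begin{equation}\label{eq.growth}
\|(\Bc_LU)_p-1\|\leq\sum_{p'}w_L(p,p')\|U_{p'}-1\|+C_L[U]^2\leq2L^2[U].
\end{equation}

For $b\in\ell^2$, let $H_Mb$ minimize $|da|_2^2$ subject to $P_Ma=b$. Only $dH_Mb$ is unique, and only it will matter. Estimates of the following kind go back to \cite{Ba84}.

\begin{lemma}\label{lem.lin}
Uniformly in $M$, for $0<|y-y'|\leq M$ we have
\begin{equation}\label{eq.H}
|dH_Mb(y)|+\Big(\frac M{|y-y'|}\Big)^{1/2}|dH_Mb(y)-dH_Mb(y')|\leq CM^{-2}\sum_xe^{-\kappa|x-y/M|}|db(x)|.
\end{equation}
In particular $dH_M$ extends to forms of polynomial growth. If $db$ is constant, then $dH_Mb=M^{-2}db$.
\end{lemma}
\begin{proof}
Put $A_\mu(z)=Ma_{Mz,Mz+e_\mu}$ for $z\in M^{-1}\Zb^4$. The problem decouples in the Fourier variable $\theta$ of $b$, which we let range over $[-\frac{3\pi}2,\frac{3\pi}2]^4$. Write $A=\sum_lA_le^{i\theta^l\cdot z}$, where $\theta^l=\theta+2\pi l$ and $|l|<M/2$. Define a vector $\partial_l$ and a diagonal matrix $u_l$ by
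\[(\partial_l)_\mu=M(e^{i\theta^l_\mu/M}-1),\qquad(u_l)_{\mu\mu}=\frac{e^{i\theta_\mu}-1}{(\partial_l)_\mu}\prod_\nu\frac{\sin(\theta^l_\nu/2)}{M\sin(\theta^l_\nu/2M)}.\]
We have to minimize $\sum_l|\partial_l\wedge A_l|^2$ subject to $\sum_lu_lA_l=b$. Note that $|u_l|\leq C\prod_\nu(1+|l_\nu|)^{-1}$, that $|u_0^{-1}|\leq C$, and that $|\partial_l|\asymp|l|$ for $l\neq0$.

Eliminate $A_0$ using the constraint. Since $u_0^{-1}u_l\partial_l$ is parallel to $\partial_0$, adding a multiple of $\partial_l$ to $A_l$ does not change the energy. So for $l\neq0$ we may replace $|\partial_l\wedge A_l|^2$ by $|\partial_l|^2|A_l|^2$. Let $E$ be the matrix of the form $v\mapsto|\partial_0\wedge u_0^{-1}v|^2$, and let $\Gamma=\sum_{l\neq0}|\partial_l|^{-2}u_lu_l^*$. The minimizer is then
\[\mathsf j=(1+E\Gamma)^{-1}Eb,\qquad A_l=|\partial_l|^{-2}u_l^*\,\mathsf j\quad(l\neq0),\qquad A_0=u_0^{-1}(b-\Gamma\mathsf j),\]
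and the minimum is $b^*\mathsf j$. The matrices $E,\Gamma$ are bounded and nonnegative, so $\det(1+E\Gamma)\geq1$. Hence all these expressions continue holomorphically to a neighborhood of fixed width, where $|\partial_l\wedge A_l|\leq C|b|(1+|l|)^{-1}\prod_\nu(1+|l_\nu|)^{-1}$. This is still summable after multiplication by $|l|^{1/2}$.

By uniqueness, $\mathsf j$ and $\sum_l\partial_l\wedge A_le^{i\theta^l\cdot z}$ are periodic in $\theta$. Shifting the contour gives \eqref{eq.H} with $|b(x)|$ on the right. As $dH_Mb$ is gauge invariant, we may use the axial gauge at the site nearest to $y/M$, and \eqref{eq.axial} gives \eqref{eq.H} with a smaller $\kappa$.

If $db$ is constant, the $1$-form $\mathsf j$ is invariant under translations and under $x\mapsto-x$, so it vanishes. It is the Lagrange multiplier of the problem, so $dH_Mb$ is co-closed. A bounded, closed and co-closed form has harmonic components and is therefore constant. The constant is determined by \eqref{eq.weights}.
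\end{proof}

Define quadratic forms and linear maps by
\[q_0(a)=\frac18\sum_{p\ni0}\langle da(p),da(p)\rangle,\qquad q_k(b)=\sum_{|y|<L^k/2}q_0(\tau_yH_{L^k}b),\qquad Q_k=\sum_xq_k\circ\tau_x,\qquad h_k=P_{L^k}H_{L^{k+1}}.\]
Lemma \ref{lem.lin} and \eqref{eq.weights} give the following facts, uniformly in $k$.
\begin{enumerate}[(L1)]
\item As a form in $db$, $q_k$ has an exponentially decaying kernel. If $db=F$ is constant, $q_k(b)=\frac12\langle F,F\rangle$.
\item For real $b$ we have $\sum_{x\in p}q_k(\tau_xb)\geq\frac12|db(p)|^2$. This is Cauchy--Schwarz, since $\sum_{p'}w_M^2\leq1$.
\item The map $dh_k$ satisfies the conclusions of Lemma \ref{lem.lin} with $M=L$.
\item The form $h_kb$ minimizes $Q_k$ subject to $P_La=b$, and $q_{k+1}(b)=\sum_{|y|<L/2}q_k(\tau_yh_kb)$.
\end{enumerate}
For a gauge invariant quadratic form $q$ we set
\[\|q\|_*:=\sup\{|q(a)|:a\text{ complex},\ |da(y)|\leq1+|y|\text{ for all }y\}.\]

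\subsection{Local functions}
\begin{definition}
For a box $X$, let $\Dc(X)$ be the set of complex connections on $X$ with $[U]_X<\delta$ and $\|U_e^{\pm1}\|<1+\sqrt\delta$ for all $e$. A \emph{local function on $X$} is a bounded holomorphic function on $\Dc(X)$ which is real on real connections and invariant under $G$-valued gauge transformations.
\end{definition}
Since $\delta\ll R^{-1}$, a connection $U\in\Dc(B_R)$ takes the form $e^a$ in the axial gauge, with $\|a_e\|\leq CR\delta$ and $\|da\|_{B_R}\leq2\delta$.

\begin{lemma}\label{lem.local}
Let $f$ be a local function on $B_r$.
\begin{enumerate}[(a)]
\item If two points of $\Dc(B_r)$ differ by a complex gauge transformation, then $f$ takes the same value at both. Thus $f$ extends holomorphically to the union of the complex gauge orbits of $\Dc(B_r)$.
\item Suppose $f(1)=0$ and $|f|\leq\delta^2$. Then $f(e^a)=q(a)+O(a^3)$ with a gauge invariant quadratic form $q$, and $|q(a)|\leq Cr^2\|da\|_{B_r}^2$. Also $|f(U)|\leq Cr^2[U]_{B_r}^2$ for real $U\in\Dc(B_r)$.
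\end{enumerate}
\end{lemma}
\begin{proof}
(a) By polar decomposition we may assume that $g=e^Y$ with $Y$ Hermitian. Put $U(z)=U^{\exp(zY)}$. Since $U(0),U(1)\in\Dc(B_r)$, the three lines theorem gives $U(z)\in\Dc(B_r)$ for $0\leq\operatorname{Re}z\leq1$. The function $f(U(z))$ is constant on the imaginary axis, hence constant.

(b) The linear term is invariant under conjugation, so it vanishes. Gauge invariance of $q$ follows from that of $f$. We have $e^a\in\Dc(B_r)$ whenever $\max_e\|a_e\|\leq\delta/8$. Both bounds now follow from \eqref{eq.axial} and the Schwarz lemma; the second is trivial if $r[U]_{B_r}\geq c\delta$.
\end{proof}

\section{Construction of effective actions}
\subsection{Admissible densities}
\begin{definition}\label{def.adm}
Let $s^r$, $r\geq R$, be local functions on $B_r$ which vanish at $U=1$ and are invariant under the lattice symmetries fixing $0$. Let $q^r$ be the quadratic part of $s^r$. We call the sequence a \emph{$k$-admissible density}, and write $s=\lim s^r$ and $q=\lim q^r$, if:
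\begin{enumerate}[({A}1)]
\item $|s^{r+1}-s^r|\leq\delta^2e^{-\sqrt r}$ on $\Dc(B_{r+1})$;
\item $|s^R(U)-q^R(a)|\leq\eta\delta^2$ on $\Dc(B_R)$, where $e^a$ is $U$ in the axial gauge at $0$;
\item $\|q-q_k\|_*\leq\eta$;
\item $q(a)=\frac12\langle F,F\rangle$ whenever $da=F$ is constant.
\end{enumerate}
We put $S_n=\sum_{x\in\Tb_n}s\circ\tau_x$ and $Q=\sum_{x\in\Zb^4}q\circ\tau_x$.
\end{definition}
The Wilson density $\frac18\sum_{p\ni0}\tr(2-U_p-U_p^{-1})$ is $0$-admissible, since $\delta\ll R^{-1}$. By (A1) and Lemma \ref{lem.local} we have $\|q-q^R\|_*\lesssim\eta^2$, and the forms $q$ of all admissible densities lie in a $\|\cdot\|_*$-compact set. Extending an axial $a$ by zero outside $B_R$, we see that $|s^r|\leq C\delta^2$. The Schwarz lemma, applied along $z\mapsto za$, improves (A2) to
\begin{equation}\label{eq.cubic}
|s^R(e^a)-q^R(a)|\leq C\eta\delta^{-1}\|da\|_{B_R}^3\qquad(a\text{ axial},\ e^a\in\Dc(B_R)).
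\end{equation}

\begin{lemma}\label{lem.coer}
Let $s$ be admissible.
\begin{enumerate}[(a)]
\item For real $U$ on $\Tb_n$ with $[U]<\delta$, we have $c\sum_p\|U_p-1\|^2\leq S_n(U)\lesssim\sum_p\|U_p-1\|^2$.
\item For a plane wave $a$ with $da(y)=Fe^{i\theta\cdot y}$, we have $q(\bar a,a)\geq c|F|^2$ and $q(\bar a,a)=\frac12|F|^2(1+O(|\theta|))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The upper bound follows from Lemma \ref{lem.local}. Let $e^{a^x}$ be $\tau_xU$ on $B_R$ in the axial gauge, with $a^x$ extended by zero. By Lemma \ref{lem.local}, \eqref{eq.cubic} and (A3),
\[|s(\tau_xU)-q_k(a^x)|\lesssim\eta[U]_{B_R(x)}^2+\sum_{r\geq R}r^2e^{-\sqrt r}[U]_{B_{r+1}(x)}^2.\]
On their common domain, the axial gauges at the corners of a plaquette $p$ differ by a constant conjugation, an exact form and terms of second order. So (L1) and (L2) give $\sum_{x\in p}q_k(a^x)\geq\frac12\|U_p-1\|^2-O_*(\eta)[U]^2_{B_{R+1}(x_p)}$, where $x_p$ is a corner of $p$. Sum over $p$, and bound each $[U]_B^2$ by $\sum_{p\subset B}\|U_p-1\|^2$. The errors total $O_*(\eta)\sum_p\|U_p-1\|^2$, which is absorbed.

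(b) The quantity $q_k(\bar a,a)=q_k(\operatorname{Re}a)+q_k(\operatorname{Im}a)$ is translation invariant, so (L2) and (A3) give the lower bound. For the second claim write $da(y)=F+F(e^{i\theta\cdot y}-1)$, and use (A4) and $\|q\|_*\leq C$.
\end{proof}

\subsection{Main estimates}\label{sec.mainest}
We now state the two estimates behind Theorems \ref{thm.main} and \ref{thm.gap}. They are proved in Sections \ref{sec.step} and \ref{sec.loop}.

\begin{prop}\label{prop.step}
There is $\delta_1\in(0,\delta/2)$ with the following property. For any large $\beta$, any $k$ and any $k$-admissible $s$, there are a $(k+1)$-admissible $s'$ and real numbers $\mathsf e$ and $\beta'=\beta+O(1)$, such that the following holds for all $3R\leq m\leq e^{c\beta}$. Take the image under $\Bc_L$ of the measure $\mathbf 1_{[U]\leq\delta_1}e^{-\beta S_{Lm}(U)}\mathrm dU$. On the set $\{[V]\leq\delta_1\}$ it has the density
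\begin{equation}\label{eq.step}
\exp\Big(\mathsf e\,m^4-\beta'S'_m(V)+O\big(\beta e^{-\sqrt m/4}+e^{-c\beta}\big)\Big).
\end{equation}
\end{prop}
\begin{prop}\label{prop.loop}
There is a bounded function $\gamma$ on the set of admissible densities such that, uniformly in $k$ and $s$ as $\beta\to\infty$,
\[\beta'=\beta-\bb\log L+\gamma(s)-\gamma(s')+o(1).\]
\end{prop}

It is important that $s',\beta',\mathsf e$ do not depend on $m$. Iterating from the Wilson density and $\beta_0=\beta$, we obtain densities $s_k$ and couplings $\beta_k$. For a small constant $c_1>0$ and $L^k\leq e^{c_1\beta}$, they satisfy
\begin{equation}\label{eq.flow}
\beta/2\leq\beta_k\leq2\beta,\qquad\beta_k=\beta-\bb\log L^k+o(\beta).
\end{equation}

Write $U^k=\Bc_L^kU$ and $n_k=nL^{-k}$. Let $\Gc_k$ be the event that $[U^j]\leq\delta_1$ for all $0\leq j\leq k$, and put $\Zc_n(A)=\Zc_n\Pb_n(A)$. Let $\err_0=0$, and $\err_k(n)=\beta e^{-\sqrt{n_k}/4}+e^{-c\beta}$ for $k\geq1$. If $n\leq e^{c_1\beta}$, and $k=0$ or $n_k\geq3R$, then
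\begin{equation}\label{eq.iter}
\Zc_n(\Gc_k\cap\{U^k\in A\})=e^{E_kn^4+O(\err_k(n))}\int_{A\cap\{[V]\leq\delta_1\}}e^{-\beta_kS_{k,n_k}(V)}\,\mathrm dV,
\end{equation}
with $E_k$ independent of $n$. Restricting the integral to $\max_e\|V_e-1\|\leq1/\beta$ gives $\log\Zc_n\geq E_kn^4-C\err_k(n)-Cn_k^4\log\beta$. On a second torus we bound \eqref{eq.iter} from above by Lemma \ref{lem.coer}(a). For $m\leq n\leq e^{c_1\beta}$ in $\Nc$, with $k=0$ or $m_k\geq3R$, this yields
\begin{equation}\label{eq.two}
\Zc_m\Big(\Gc_k\cap\Big\{\sum_p\|U^k_p-1\|^2\geq u\Big\}\Big)\leq\Zc_n^{m^4/n^4}\exp\big(C\err_k(m)+Cm_k^4\log\beta-c\beta u\big)\qquad(u\geq0).
\end{equation}

\section{Reduction to the main estimates}\label{sec.reduce}
In this section we prove Theorems \ref{thm.main} and \ref{thm.gap} assuming Propositions \ref{prop.step} and \ref{prop.loop}. All tori have sides in $\Nc$.

\subsection{Comparison of tori}
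Let $\ell<n$ be a power of $3$. Divide $\Tb_n$ into closed \emph{cells} $\ell t+[0,\ell]^4$; there is an even number of them in each direction. For a bounded function $f\geq0$ of the edges of the cell $t=0$, let $\Theta_tf$ be its copy in the cell $t$, obtained by successive reflections in faces of cells. Put $\Zc_n[f]=\Zc_n\Eb_n\prod_t\Theta_tf$.

Given the edges in two opposite lattice hyperplanes, the two halves of the torus are independent and symmetric. So $\Pb_n$ is reflection positive. The chessboard estimate (\cite{FILS78}; see also \cite{Bi09}) then states that for any set $I$ of cells, $\Eb_n\prod_{t\in I}\Theta_tf\leq(\Zc_n[f]/\Zc_n)^{|I|\ell^4/n^4}$.

As a function of one side $n'$ of a rectangular torus, $\Zc[f]$ equals $\Tr(TT^*)^{n'/2\ell}$, where $T$ is the transfer operator of a slab of cells. Hence $\Zc[f]^{1/n'}$ is nonincreasing in $n'\in2\ell\mathbb N$. Using this in each direction, we get for $\ell<m\leq n$ that
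\begin{equation}\label{eq.chess}
\Eb_n\prod_{t\in I}\Theta_tf\leq\Big(\Zc_m[f]\big/\Zc_n^{m^4/n^4}\Big)^{|I|\ell^4/m^4}.
\end{equation}

\begin{lemma}\label{lem.large}
There is $c_2>0$ such that, after decreasing $c_1$, we have $\Pb_n(\Gc_k^c)\leq e^{-c_2\beta}$ whenever $6L^k\leq n\leq e^{c_1\beta}$.
\end{lemma}
\begin{proof}
Let $C$ and $c\leq1$ be as in \eqref{eq.two}. Put $\delta'=\delta_1/4L^2$, $u=\delta'^2(2L^2)^{-2j}$ and $c_2=cu$. We fix $j$ so large that $6L^j\geq3R$ and $Ce^{-\sqrt{6L^j}/4}\leq c_2/4$. Then we take $c_1\leq c_2/8$ and argue by induction on $k$, for all $n$ at once.

\textbf{Step 1.} Apply \eqref{eq.chess} with $\ell=3$ and $m=6$ to the event that $\|U_p-1\|>\delta_1$ for one plaquette. Since $\Zc_n\geq\beta^{-Cn^4}$, we get $\Pb_n(\Gc_0^c)\leq6n^4(\beta^Ce^{-\beta\delta_1^2/2})^{1/16}\leq n^4e^{-2c_2\beta}$.

\textbf{Step 2.} Assume the claim for $k$, and let $m=6L^k$. Let $A$ be the event that $\|U^k_p-1\|>\delta'$ for some $p\subset\{1,2\}^4$. It depends only on the cell $[0,3L^k]^4$, and its reflected copies are translates of it. Put $i=\max(k-j,0)$. By \eqref{eq.growth}, $[U^i]^2\geq u$ on $A\cap\Gc_k$. By the induction hypothesis, $\Zc_m(\Gc_k^c)\leq2e^{-c_2\beta}\Zc_m(\Gc_i)$. We bound both contributions by \eqref{eq.two} at level $i$, where $m_i\leq6L^j$, and obtain
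\[\Zc_m[\mathbf 1_A]\leq\Zc_m(A)\leq\Zc_n^{m^4/n^4}e^{-c_2\beta/2}.\]
By \eqref{eq.chess}, the $\Pb_n$-probability that $A$ occurs in $64$ given cells is at most $e^{-2c_2\beta}$.

\textbf{Step 3.} On $\Gc_k\setminus\Gc_{k+1}$ there is $p$ with $\|U^{k+1}_p-1\|>\delta_1$. By \eqref{eq.weights} and \eqref{eq.growth}, at least $L^2/2$ plaquettes $p'$ in the four blocks of $p$ have $\|U^k_{p'}-1\|>\delta'$. Each of them lies in a cube $x+\{1,2\}^4$. There are $81$ classes of $x$ modulo $3$, and a cube has $24$ plaquettes. So for one of the $81$ translates of the grid of cells, $A$ occurs in at least $64$ cells near $p$. By Step 2, $\Pb_n(\Gc_k\setminus\Gc_{k+1})\leq Cn^4e^{-2c_2\beta}$. Summing these bounds over the levels, of which there are at most $\beta$, proves the claim for $k+1$.
\end{proof}

\begin{lemma}\label{lem.free}
If $(\log\beta)^3\leq m\leq e^{c_1\beta/5}$, then $\Zc_m\leq\Zc_n^{m^4/n^4}\exp(C(\log\beta)^{13})$ for every finite $n\geq m$.
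\end{lemma}
\begin{proof}
Choose $k$ with $(\log\beta)^3\leq m_k<L(\log\beta)^3$. By Lemma \ref{lem.large}, $\Zc_m\leq2\Zc_m(\Gc_k)$. So \eqref{eq.two} with $u=0$ settles the case $n\leq e^{c_1\beta}$. For larger $n$, let $n'$ be the largest element of $\Nc$ below $e^{c_1\beta}$. Cutting both tori into cubes of side $n'$ shows that $n^{-4}\log\Zc_n$ and $n'^{-4}\log\Zc_{n'}$ differ by at most $C\beta/n'\leq m^{-4}$.
\end{proof}

\subsection{Gaussian approximation}
Let $\beta\to\infty$ and $k=k(\beta)$ with $L^k\leq e^{c_1\beta/6}$. Suppose that the quadratic part of $s_k$ converges in $\|\cdot\|_*$, and let $Q_\infty$ be the sum of the translates of the limit. Let $\bff$ be the centered Gaussian $2$-form on $\Zb^4$ with
\begin{equation}\label{eq.var}
\Eb\langle\bff,\psi\rangle^2=\sup_a\big(2\langle da,\psi\rangle-2Q_\infty(a)\big),
\end{equation}
where $a$ runs over finitely supported real $1$-forms.

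\begin{lemma}\label{lem.gauss}
If $\beta L^k\leq n<\infty$, then in the axial gauge at $0$, the field $\sqrt{\beta_k}(U^k_p-1)$ converges under $\Pb_n$ to $\bff(p)$, in the sense of finite-dimensional distributions.
\end{lemma}
\begin{proof}
Both laws are invariant under constant conjugation. So it suffices to consider $O=\phi(\sqrt{\beta_k}(U^k_\cdot-1))$, where $\phi$ is bounded, Lipschitz, conjugation invariant, and depends on finitely many plaquettes. Translate $O$ so that it depends only on $U^k$ in $[1,\ell-1]^4$, with $\ell$ a fixed power of $3$. Choose $J\in\Nc$ with $(\log\beta)^{10}\leq J<3(\log\beta)^{10}$, and put $m=JL^k$. On $\Tb_m$, let $\bar O$ be the average of the $(J/\ell)^4$ copies $\Theta_tO$. We claim that for each $\epsilon>0$ and large $\beta$,
\begin{equation}\label{eq.ld}
\Pb_m\big(\bar O>\Eb\phi(\bff)+\epsilon\big)\leq e^{-c(\epsilon,\phi)J^4}.
\end{equation}

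\textbf{Step 1.} Write $V=U^k$, $S=S_{k,J}$, and let $Q$ be the quadratic form of $s_k$. By Lemma \ref{lem.large} and \eqref{eq.two}, we may restrict to the event that $\Gc_k$ holds and $\sum_p\|V_p-1\|^2\leq J^5/\beta$. By \eqref{eq.iter}, on $\Gc_k$ the density of $V$ is proportional to $e^{-\beta_kS+o(1)}$.

Cut $\Tb_J$ open to the box $\Lambda=[1,J]^4$, and let $\Lambda'$ be the set of sites at distance more than $\sqrt J$ from its complement. Fix the gauge on a spanning tree of $\Lambda$ that contains a spanning tree of $\Lambda\setminus\Lambda'$. On our event, $V=\exp(a/\sqrt{\beta_k})$ in $\Lambda$ with $|a_e|\leq J^C$. Let $v$ denote the values of $a$ on the non-tree edges touching $\Lambda'$. Let $\omega$ denote the remaining non-tree edge variables of $\Tb_J$; there are at most $CJ^{7/2}$ of them.

Extend $a$ by zero, and let $v_*(\omega)$ minimize $Q(a)$ over $v$. Let $f_*$ be the resulting $da$ on $\Lambda$. By Lemma \ref{lem.coer}(b), $|v_*|\leq J^C$. For $v$ bounded by any fixed power of $J$ we have
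\begin{equation}\label{eq.split}
\beta_kS(v,\omega)=\beta_kS(v_*,\omega)+Q(v-v_*)+o(1).
\end{equation}
Indeed, by (A1) we may replace $s_k$ and its quadratic part by their truncations at $r=\lfloor\sqrt J/3\rfloor$. The terms involving $v$ then depend only on edges of $\Lambda$, and their cubic Taylor remainders total $O(J^C\beta^{-1/2})$.

\textbf{Step 2.} By Lemma \ref{lem.coer}(a), $\beta_kS(v_*,\omega)\geq c|f_*|_2^2-o(1)$. If all of $\omega$ is within $1/\beta$ of the identity, then $\beta_kS(v_*,\omega)=o(1)$, and this set of $\omega$ has measure at least $\beta^{-CJ^{7/2}}$. We use it to bound the normalization from below. Let $\mathbf v$ be Gaussian with density proportional to $e^{-Q(v)}$. For a $2$-form $f$ on $\Lambda$, let $\bar\phi(f)$ be the average of the reflected copies of $\phi$, so that $\bar O=\bar\phi(da)+o(1)$. By \eqref{eq.split}, the probability we have to bound is at most
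\[\beta^{CJ^{7/2}}\sup_{f_*}e^{-c|f_*|_2^2}\,\Pb\big(\bar\phi(f_*+d\mathbf v)>\Eb\phi(\bff)+\epsilon/2\big).\]

The covariance of $d\mathbf v$ is given by \eqref{eq.var}, with $Q$ in place of $Q_\infty$ and with $a$ supported on the edges touching $\Lambda'$. It therefore converges to that of $\bff$, uniformly over cells far from the complement of $\Lambda'$. Hence $\Eb\bar\phi(d\mathbf v)\to\Eb\phi(\bff)$. The function $\bar\phi$ has Lipschitz constant $C_\phi J^{-2}$ for the norm $|\cdot|_2$. If $|f_*|_2\leq\epsilon J^2/4C_\phi$, then Gaussian concentration and $Q(v)\geq c|dv|_2^2$ bound the last probability by $e^{-c(\epsilon,\phi)J^4}$. Otherwise $e^{-c|f_*|_2^2}$ obeys such a bound. As $J^{7/2}\log\beta=o(J^4)$, this proves \eqref{eq.ld}.

\textbf{Step 3.} For small $z=z(\epsilon,\phi)>0$, \eqref{eq.ld} gives $\Zc_m[e^{zO}]\leq2\Zc_m\exp\big(z(J/\ell)^4(\Eb\phi(\bff)+\epsilon)\big)$. Jensen's inequality, \eqref{eq.chess} with $|I|=1$, and Lemma \ref{lem.free} then yield
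\[\Eb_nO\leq z^{-1}\log\Eb_ne^{zO}\leq\Eb\phi(\bff)+\epsilon+Cz^{-1}(\ell/J)^4(\log\beta)^{13}.\]
The last term tends to zero. The same argument for $-\phi$ completes the proof.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm.main} assuming Propositions \ref{prop.step}--\ref{prop.loop}]
Take $\lambda_0^2<c_1/6$. At fixed $\beta$, the marginals of $\Pb_n$ on a finite set of edges have densities bounded uniformly in $n$. So weak convergence to $\Pb_\infty$ extends to bounded measurable local functions, and it suffices to treat finite $n$.

Fix a large $M_0$, and write $\eps^{-1}=ML^k$ with $M_0\leq M<LM_0$. Along a subsequence, $M$ is constant and the quadratic part of $s_k$ converges. By Lemma \ref{lem.gauss}, \eqref{eq.lin}, \eqref{eq.weights} and \eqref{eq.flow},
\[\sqrt\beta\,F_\eps(p)\xrightarrow{\ \mathrm{law}\ }(1-\bb\lambda^2)^{-1/2}\sum_{p'}w_M(p,p')\,\bff(p').\]

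By Lemma \ref{lem.coer}(b), the covariance of $\bff$ has the symbol $\Pi(\theta)+O(|\theta|)$, uniformly over all possible limits. Here $\Pi(\theta)$ is the symbol of $\Pi$, which is homogeneous of degree $0$. In the variable $\vartheta=M\theta\in[-\pi M,\pi M]^4$, the Fourier transform of $M^{-2}w_M(p,\cdot)$ is bounded by $C\prod_\nu(1+|\vartheta_\nu|)^{-1}$, which is square integrable. As $M\to\infty$, it converges pointwise to the transform of the test function defining $\bF(p)$. By dominated convergence, every subsequential limit is thus Gaussian, with a covariance that differs from the one in \eqref{eq.main} by an error tending to $0$ as $M_0\to\infty$. Since $M_0$ is arbitrary, this proves \eqref{eq.main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gap}]
Let $K=\lfloor\lambda_0^2\beta/\log3\rfloor$ and $O=\min(1,\beta|F_\eps(p)|^2)$, where $p$ is a plaquette in the directions $2,3$ lying in $\{x_1=1\}$. Then $O$ is gauge invariant and depends only on edges in $\{x_1>0\}$. Let $O_t$ be its translate by $te_1$, and let $\Theta$ be the reflection in $\{x_1=0\}$. By reflection positivity, $\varrho(t)=\Cov(\Theta O,O_{2t})$ is nonnegative and satisfies $\varrho(t)^2\leq\varrho(t-1)\varrho(t+1)$. Also $\varrho(0)\leq1$.

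By Theorem \ref{thm.main}, $\varrho(3^K)$ converges to the covariance of one nonconstant function evaluated at $\bF(p)$ and at $\bF(p+4e_1)$. The cross-covariance of these two vectors is a positive multiple of the identity. Indeed the relevant entry of $\Pi(\theta)$ is $(\theta_2^2+\theta_3^2)/|\theta|^2$, whose Fourier transform in $\theta_1$ is positive. Expanding in Hermite polynomials shows that the limit is positive. So $\varrho(3^K)\geq c$ for large $\beta$, and log-convexity gives $\varrho(t)\geq c^{t/3^K}$ for $t\geq3^K$. The mass gap is therefore at most $C3^{-K}$.
\end{proof}

\section{Proof of the one-step estimate}\label{sec.step}
In this section we prove Proposition \ref{prop.step}. Fix $k$ and a $k$-admissible $s$. Blocks are $L$-blocks; $x$ denotes coarse sites and $y$ fine sites.

\subsection{Fluctuation coordinates}
Using gauge transformations $g$ that are trivial at the block centers, put $U$ in the axial gauge in each block. Write $U_e=e^{Z_e}$ for an edge inside the block of $x$, and $U_e=e^{Z_e}V_{xx'}$ for an edge leading from that block to the block of $x'=x+e_\mu$. In both cases we attach $Z_e$ to $x$. It transforms by conjugation at $x$ under coarse gauge transformations.

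The central edge between the two blocks enters only the component $(x,x')$ of $\Bc_LU$, with coefficient $L^{-3}$ in \eqref{eq.lin}. By the implicit function theorem, the equation $\Bc_LU=V$ determines $Z$ on the central edges as a holomorphic function of $V$ and of the small values of $Z$ on the other non-tree edges. (To solve the equation for $(x,x')$, first make $V_{xx'}=1$ by a gauge transformation at $x'$.) From now on $Z=(Z_x)$ denotes these free values, and $|Z|$ their sup norm. We have
\begin{equation}\label{eq.jac}
\mathrm dU=e^{\sum_xj_x}\,\mathrm dg\,\mathrm dV\,\mathrm dZ,
\end{equation}
where $j_x$ is holomorphic, gauge invariant, bounded by $C_L$, and depends on $V,Z$ within distance $1$ of $x$. Every real $U$ with $[U]\leq\delta$ has such coordinates, with $|Z|\leq C_L[U]$.

Let $\iota Z$ be the linearization of $\log U$ at $V=1$. If $d\iota Z$ vanishes on two adjacent blocks, then $\iota Z$ vanishes inside them and is constant on the edges between them, and the constraint forces this constant to be zero. So $|Z|_2\leq C_L|d\iota Z|_2$. By (L1) and (L2), the Hessian $\bH$ of $Z\mapsto Q_k(\iota Z)$ has an exponentially decaying kernel and satisfies $\bH\geq c_L$. Since $P_L\iota Z$ is exact by \eqref{eq.lin}, (L4) gives
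\begin{equation}\label{eq.orth}
Q_k(h_kb+\iota Z)=Q_k(h_kb)+\tfrac12\langle Z,\bH Z\rangle.
\end{equation}

Let $Z(b)$ be the linearized $Z$-coordinate of $h_kb$. It is a local linear function of $dh_kb$. Put $R_0=\lfloor R/100\rfloor$. Define $Z^\circ_x(V)=Z(b)_x$, where $e^b$ is $V$ on $B_{R_0}(x)$ in the axial gauge at $x$, and $b$ is extended by zero. Let $U(V,\zeta)$ be the connection with coordinates $V$ and $Z=Z^\circ(V)+\zeta$.

We use thresholds $\delta\gg\delta_0\gg\delta_1\gg\delta_2\gg\delta_3$, each ratio being a sufficiently large constant $C_L$. Suppose $3R_0\leq r_0\leq R$, $V\in\Dc(B_{r_0}(x))$ and $|\zeta|\leq4\delta_0$. Pass to the axial gauge $V=e^b$ at $x$ on this ball, and extend $b$ by zero. By (L3), on the blocks of $B_{R_0}(x)$ we have
\begin{equation}\label{eq.abel}
U(V,\zeta)=\exp\big(a+O_*(\eta^2\delta)\big),\qquad|a_e|\lesssim\delta,\qquad da=dh_kb+d\iota\zeta.
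\end{equation}
Indeed the errors are $O_*(\delta e^{-\kappa R_0})$ from the truncations of $b$, and $O_*(\delta^2)$ from nonlinear terms. In particular $[U(V,\zeta)]\leq\delta/4$. For real fields on a torus with $[V]\leq\delta_1$, we also get
\begin{equation}\label{eq.sandwich}
|\zeta|\leq\delta_2\ \Longrightarrow\ [U(V,\zeta)]\leq\delta_1\ \Longrightarrow\ |\zeta|\leq\delta_0/2.
\end{equation}

\begin{lemma}\label{lem.domain}
Let $V\in\Dc(B_r)$ and $|\zeta|\leq4\delta_0$. On the union $X$ of the blocks of $B_{r-4R_0}$, the connection $U(V,\zeta)$ is complex gauge equivalent to an element of $\Dc(X)$.
\end{lemma}
\begin{proof}
We spread the non-unitary part of $V$ across the blocks. Let $\chi_x(y)=\prod_\nu(1-|y_\nu/L-x_\nu|)_+$. Let $W_{yx}$ be the product of $V$ along a shortest path from the block of $y$ to $x$, and put $\mathsf m_y=\sum_x\chi_x(y)W_{yx}W_{yx}^*$. For an edge $(y,y')$ and $x$ nearby, we have $U_{yy'}W_{y'x}=W_{yx}+O(C_L\delta)$ and $W_{yx}W_{yx}^*=1+O(\sqrt\delta)$. The differences $\chi_x(y')-\chi_x(y)$ are $O(1/L)$ and sum to zero. Therefore
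\[U_{yy'}\mathsf m_{y'}U_{yy'}^*=\mathsf m_y+O(\sqrt\delta/L+C_L\delta).\]
Let $g_y$ be $\mathsf m_y^{-1/2}$, normalized to determinant one. Then $\|(U^g_e)^{\pm1}\|\leq1+C\sqrt\delta/L+C_L\delta<1+\sqrt\delta$. As $g=1+O(\sqrt\delta)$, also $[U^g]<\delta$.
\end{proof}

\subsection{The fluctuation action}
Let $\varpi$ be a complex number with $|\varpi|\leq\eta^2\delta^2$; its physical value is $1/\beta$. Set
\[\sigma_x(\zeta)=\sum_{|y-Lx|<L/2}s^\rho(\tau_yU(V,\zeta))-\varpi j_x,\qquad\sigma=\sum_x\sigma_x,\qquad\sigma^t=t\sigma+\tfrac{1-t}2\langle\zeta,\zeta\rangle\quad(0\leq t\leq1).\]
We use these definitions in two settings.
\begin{itemize}
\item The \emph{$r$-system}, for $r\geq R$. Here $V\in\Dc(B_r)$, $\rho=\lfloor Lr/8\rfloor$, $\zeta$ is supported in $X=B_{r/4}$, and $x$ runs over $B_{r/2}$. This range includes every term that depends on $\zeta$.
\item The \emph{torus system}. Here $V$ is real with $[V]\leq\delta_1$, $\rho=\infty$, and $x$ runs over $X=\Tb_m$.
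\end{itemize}
By Lemmas \ref{lem.local}(a) and \ref{lem.domain}, $\sigma_x$ is holomorphic for $|\zeta|<4\delta_0$, and is bounded there by $C_L\delta^2$. For matrices indexed by $X$ we use the submultiplicative norm
\[\|\Mc\|_\ws=\sup_x\sum_{x'}\ws(|x-x'|)\,|\Mc_{xx'}|,\qquad\ws(d)=e^{10\sqrt d}.\]

\begin{lemma}\label{lem.hess}
In both settings $|\nabla\sigma(0)|\lesssim\eta\delta$, and $\|\nabla^2\sigma(\zeta)\|_\ws\leq C_L$ for $|\zeta|\leq2\delta_0$. Moreover, let $\Mc(u)$ be a measurable family of averages of the matrices $\nabla^2\sigma^t(\zeta)$ over $|\zeta|\leq2\delta_0$, with $V$ and $t$ fixed. Then the propagator of $\dot v=-\Mc(u)v$ satisfies
\begin{equation}\label{eq.prop}
\|\Phi(u,u')\|_\ws\leq C_Le^{-c_L(u-u')}\qquad(u\geq u').
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Write $s^\rho=s^R+\sum_{R\leq i<\rho}(s^{i+1}-s^i)$. A term with index $i$ depends on $\zeta$ in a ball of radius $i/L+2$, and at most $C_Li^4$ such terms involve a given $\zeta_x$. By (A1) and Cauchy's estimates, these terms contribute $O_*(\eta^2\delta)$ to the gradient. They contribute at most $C_L\sum_{i\geq R}i^8\ws(2i/L+4)e^{-\sqrt i}\lesssim\eta$ to $\|\nabla^2\sigma\|_\ws$. The terms $\varpi j_x$ obey the same bounds.

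Now fix $x$ and work in the gauge of \eqref{eq.abel}. The terms $s^R$ that involve $\zeta_x$ depend on $\zeta$ only within distance $d_0=2R/L+4$ of $x$. Set $\zeta=0$ outside $B_{R_0}(x)$. By \eqref{eq.abel}, (A2), (A3) and (L1), their sum equals $Q_k(h_kb+\iota\zeta)+O_*(\eta\delta^2)$, up to a function independent of $\zeta_x$. By \eqref{eq.orth} and Cauchy's estimates, its derivative in $\zeta_x$ at $0$ is $O_*(\eta\delta)$, and its second derivatives are $\bH_{xx'}+O_*(\eta)$. Since $L\geq10^4$, we have $\ws(d_0)\leq C\eta^{-1/2}$. Thus in the axial gauge at $x$,
\begin{equation}\label{eq.row}
\sum_{x'\in X}\ws(|x-x'|)\,\big|\nabla_x\nabla_{x'}\sigma(\zeta)-\bH_{xx'}\mathbf 1_{|x-x'|\leq R_0}\big|\lesssim\eta^{1/2}.
\end{equation}
The gauge transformation used is within $O_*(\sqrt\delta)$ of a unitary one, so the first two claims follow.

\textbf{Step 2.} Let $\bH'$ be the restriction of $t\bH+1-t$ to $X\cap B_{R_0/2}(x)$, extended by the identity. Then $\bH'\geq c_L$. After conjugation by $e^{\kappa'|\cdot-x|}$ with small $\kappa'=c_L$, its real part is still at least $c_L/2$; this is the argument of \cite{CT73}. Hence $|(e^{-u\bH'})_{xx'}|\leq C_Le^{-c_Lu-c_L|x-x'|}$. Fix $u_0=C_L$ such that row $x$ of $e^{-u_0\bH'}$ has weighted norm at most $1/4$.

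The matrix $\bH$ commutes with constant conjugations. So in the axial gauge at $x$, \eqref{eq.row} also holds for the rows $x'\in B_{R_0/4}(x)$. These rows of $\Mc(u)-\bH'$ therefore have weighted norm $o(1)$ as $R\to\infty$, and all other rows have norm at most $C_L$. Consider row $x$ of Duhamel's formula
\[\Phi(u'+u_0,u')=e^{-u_0\bH'}-\int_0^{u_0}e^{-(u_0-u)\bH'}(\Mc(u'+u)-\bH')\,\Phi(u'+u,u')\,\mathrm du.\]
Here $\|\Phi\|_\ws\leq e^{C_Lu_0}$, and row $x$ of the first factor has weighted mass $o(1)$ outside $B_{R_0/4}(x)$. So this row has weighted norm at most $1/4+o(1)$. Undoing the gauge transformation, we get $\|\Phi(u'+u_0,u')\|_\ws\leq1/2$, and \eqref{eq.prop} follows by iteration.
\end{proof}

\subsection{The new density}
Let $\xi(u)$, $-r\leq u\leq0$, be a measurable path with the same components as $\zeta$, possibly complex, with $|\xi|\leq\delta_3$. In the torus system we take $r=\lfloor m/3\rfloor$. Define $\zeta^t=\xi+v$ by
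\begin{equation}\label{eq.ode}
\dot v=-\nabla\sigma^t(\xi+v)+\xi,\qquad v(-r)=0.
\end{equation}
We can write $\nabla\sigma^t(\zeta)=t\nabla\sigma(0)+\Mc\zeta$ with an averaged Hessian $\Mc$. By Lemma \ref{lem.hess} and a continuity argument, the solution exists up to time $0$, and
\begin{equation}\label{eq.size}
|\zeta^t(u)|\leq C_L\big(|\nabla\sigma(0)|+\sup|\xi|\big)\leq\delta_2/2.
\end{equation}
It depends holomorphically on $V$, $\xi$ and $\varpi$. Define
\[\pi_x(\zeta)=\sigma_x(\zeta)-\langle\nabla\sigma_x(0),\zeta\rangle+\langle\nabla_x\sigma(0),\zeta_x\rangle-\tfrac12\langle\zeta_x,\zeta_x\rangle,\qquad Y_x=\int_0^1\pi_x(\zeta^t(0))\,\mathrm dt.\]
The two middle terms cancel in the sum over $x$, so $\sum_x\pi_x=\partial_t\sigma^t$. Their purpose is to make the linear part of each $\pi_x$ small. We write $Y^r(V,\xi,\varpi)$ for $Y_0$ in the $r$-system.

\begin{lemma}\label{lem.locality}
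For the same data, $|Y^{r+1}-Y^r|\leq C_L\delta^2e^{-3\sqrt r}$. The same bound holds with $Y_0$ of the torus system in place of $Y^{r+1}$.
\end{lemma}
\begin{proof}
Restrict the solution of the larger system to $X=B_{r/4}$, and subtract the solution of the $r$-system. The difference $z$ satisfies $|z(-r)|\leq\delta$ and $\dot z=-\Mc(u)z+\psi$. The forcing $\psi$ has two sources. The values of $\zeta$ outside $X$ contribute at most $C_L\delta/\ws(\dist(x,X^c))$ at $x$, by the bound on the Hessian. The change of $\rho$ contributes at most $C_L\delta r^5e^{-\sqrt\rho}$, by (A1). So \eqref{eq.prop} gives $|z_x(0)|\leq C_L\delta e^{-3\sqrt r}$ on $B_{r/8}$, because $10/\sqrt8>3$.

In $\pi_0$ we may replace $\rho$ by $\lfloor Lr/10\rfloor$ in both systems, again by (A1). The resulting function depends only on $\zeta$ in $B_{r/8}$, and has Lipschitz constant $C_L\delta$.
\end{proof}

Let $\xi$ be the stationary real solution of $\mathrm d\xi=-\xi\,\mathrm du+\sqrt{2/\beta}\,\mathrm dW$, with independent $\gf$-valued Brownian motions on the free edges. Put $\bar\xi_e(u)=\xi_e(u)\mathbf 1_{|\xi_e(u)|\leq\delta_3}$. Define
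\[\bar s^r(V)=Y^r(V,0,0),\qquad\hat s^r(V)=\Eb Y^r(V,\bar\xi,1/\beta)-\Eb Y^r(1,\bar\xi,1/\beta),\]
and average both over the lattice symmetries fixing $0$. This averaging preserves all the bounds below. The law of $\bar\xi$ is gauge invariant, so these are local functions on $B_r$. Both vanish at $V=1$. We call $\bar s$ the \emph{classical} density.

Let $\mu\leq1$ be the larger of $\sup|\bar\xi|/\delta_3$ and $\beta^{-1/2}/\eta\delta$, where the supremum is over the $(r+1)$-system. Then $\Eb\mu^2=O(r^5/\beta)$. The function $z\mapsto Y^r(V,z\bar\xi,z^2/\beta)$ is holomorphic for $|z|<1/\mu$. As $\bar\xi$ is symmetric in law, only its even part contributes to the expectation. The Schwarz lemma and Lemma \ref{lem.locality} thus give
\begin{equation}\label{eq.quantum}
\hat s^R-\bar s^R=O(1/\beta),\qquad(\hat s-\bar s)^{r+1}-(\hat s-\bar s)^r=O(1/\beta)\,e^{-2\sqrt r}.
\end{equation}

\subsection{Concluding the proof}\label{sec.conclude}
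The proof is divided into 3 steps.

\textbf{Step 1.} We show that $\bar s$ satisfies (A1)--(A3) at level $k+1$, with the bounds halved. For (A1) this is Lemma \ref{lem.locality}.

Let $V\in\Dc(B_R)$ equal $e^b$ in the axial gauge, with $b$ extended by zero. Let $a^y$ be $\tau_yh_kb$ in the axial gauge. For zero noise, \eqref{eq.size} gives $|\zeta^t|\lesssim\eta\delta$. Hence $\pi_0(\zeta^t)=\sigma_0(0)+O_*(\eta^2\delta^2)$. With (A1) and \eqref{eq.abel}, this gives
\[\bar s^R(V)=\tilde q(b)+\tilde c(b)+O_*(\eta^2\delta^2),\qquad\tilde q(b):=\sum_{|y|<L/2}q(a^y),\qquad\tilde c(b):=\sum_{|y|<L/2}\big(s^R(e^{a^y})-q^R(a^y)\big).\]
By (L3), $\|da^y\|_{B_R}\leq CL^{-2}\delta$. So \eqref{eq.cubic} gives $|\tilde c|\leq CL^{-2}\eta\delta^2$. As $\tilde c$ vanishes to third order, Cauchy's estimate along $z\mapsto zb$ shows that the quadratic part of $\bar s^R$ satisfies $|\bar q^R(b)-\tilde q(b)|\lesssim\eta^2\|db\|_{B_R}^2$. This proves (A2) with $CL^{-2}\eta+O_*(\eta^2)\leq\eta/2$ in place of $\eta$.

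Next let $b$ be any axial form with $|db(x)|\leq1+|x|$. Cutting it off outside $B_R$ changes $\bar q(b)$ and $\tilde q(b)$ by $O_*(\eta^2)$, by (A1) and (L3). Hence $\|\bar q-\tilde q\|_*\lesssim\eta^2$. By (L4),
\[\tilde q(b)-q_{k+1}(b)=\sum_{|y|<L/2}(q-q_k)(a^y).\]
By (L3), $da^y=F+f$, where $F$ is constant, $|F|\leq CL^{-2}$ and $|f(y')|\leq CL^{-5/2}(1+|y'|)$. The form $q-q_k$ vanishes on constant curvatures, by (A4) and (L1). So each of the $L^4$ terms is at most $C\eta L^{-9/2}$, and
\[\|\bar q-q_{k+1}\|_*\leq CL^{-1/2}\eta+O_*(\eta^2)\leq\eta/2.\]

\textbf{Step 2.} We prove \eqref{eq.step} with $\beta\hat s$ in place of $\beta's'$. Consider the torus system with $\varpi=1/\beta$. By \eqref{eq.jac}, the density we want is the integral of $e^{-\beta\sigma(\zeta)}$ over $\{\zeta:[U(V,\zeta)]\leq\delta_1\}$.

Let $\Omega$ be the convex set of real $\zeta$ with $|\zeta|\leq\delta_0$, and let $\nu_t$ be the probability measure on $\Omega$ proportional to $e^{-\beta\sigma^t}$. By \eqref{eq.prop} for constant $\Mc$, we have $\nabla^2\sigma^t\geq c_L$ on $\Omega$. The measure $\nu_t$ is stationary for
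\[\mathrm d\zeta=-\nabla\sigma^t(\zeta)\,\mathrm du+\sqrt{2/\beta}\,\mathrm dW\]
with normal reflection at $\partial\Omega$. This equation is well posed in a convex domain \cite{Ta79}. By convexity, two solutions driven by the same $W$ approach each other in $\ell^2$ at rate $c_L$.

Outside an event of probability $O(m^5e^{-c\beta})$, with $c$ depending on $\delta_3$, we have $\bar\xi=\xi$ on the whole torus during $[-r,0]$. In that case, by \eqref{eq.ode} and \eqref{eq.size}, $\zeta^t$ solves the same equation and never meets $\partial\Omega$. So $\zeta^t(0)$ is within $C_Lm^2\delta e^{-c_Lr}\leq\delta_2/2$ of a sample from $\nu_t$.

This has two consequences. First, $\nu_1(|\zeta|>\delta_2)=O(m^5e^{-c\beta})$. By \eqref{eq.sandwich}, we may therefore integrate over all of $\Omega$. Second,
\[-\frac1\beta\log\frac{\int_\Omega e^{-\beta\sigma}\,\mathrm d\zeta}{\int_\Omega e^{-\beta\langle\zeta,\zeta\rangle/2}\,\mathrm d\zeta}=\int_0^1\nu_t\Big(\sum_x\pi_x\Big)\mathrm dt=\sum_x\Eb Y_x+O(m^6e^{-c_Lr}+m^9e^{-c\beta}).\]
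The denominator is the $m^4$-th power of a number independent of $m$. By Lemma \ref{lem.locality}, $\Eb Y_x$ equals $\hat s(\tau_xV)+\lim_{r'\to\infty}\Eb Y^{r'}(1,\bar\xi,1/\beta)$, up to $O(e^{-\sqrt r})$. After decreasing $c$, this proves \eqref{eq.step} with $\beta\hat S_m$, before the averaging over symmetries. The density itself is symmetric, so the formula also holds after averaging. Letting $\beta\to\infty$ with $s$ and $m$ fixed, and using \eqref{eq.quantum}, we obtain in addition
\begin{equation}\label{eq.classical}
\bar S_m(V)=\min_{\zeta\in\Omega}S_{Lm}(U(V,\zeta))+O(e^{-\sqrt m/4}).
\end{equation}

\textbf{Step 3.} It remains to arrange (A4). Let $\mathsf T=\operatorname{diag}(i,-i,0,\dots,0)$, so that $\langle\mathsf T,\mathsf T\rangle=2$. For real $f$ with $|f|<\delta_1$, define the constant magnetic field
\[U^f_{yy'}=\exp\big(\tfrac12f(y_1y_2'-y_2y_1')\mathsf T\big).\]
The function $s^r(U^f)$ extends holomorphically to $|\operatorname{Im}f|<c\delta/r$. So by (A1), $s(U^f)$ is smooth in $f$, with bounds uniform in $s$. By symmetry and simplicity of $\gf$, the quadratic part of any symmetric density is a multiple of $\langle F,F\rangle$ on constant curvatures. Hence (A4) says exactly that $s(U^f)=f^2+O(f^3)$.

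The connection $U^f$ is a \emph{critical point} of $\sum_xs\circ\tau_x$, for any symmetric density satisfying (A1). Indeed the gradient commutes with the diagonal subgroup, so it is a diagonal $1$-form. It is translation invariant, because translations act on $U^f$ by diagonal gauge transformations. It is also invariant under $y\mapsto-y$, so it vanishes.

By \eqref{eq.lin} and \eqref{eq.weights}, $\Bc_LU^{f/L^2}$ is gauge equivalent to $U^f$. If $m^2f\in2\pi\Zb$, then $U^{f/L^2}$ is gauge equivalent to a connection on $\Tb_{Lm}$. Being critical, this connection is the minimizer of the convex problem \eqref{eq.classical}. Letting $m\to\infty$ and using continuity in $f$, we get $\bar s(U^f)=L^4s(U^{f/L^2})$. Thus $\bar s$ satisfies (A4).

Now define
\begin{equation}\label{eq.g}
g(f):=\beta(\hat s-\bar s)(U^f)=\alpha f^2+O(f^3).
\end{equation}
By \eqref{eq.quantum}, $\alpha=O(1)$ and the remainder is uniform. Put $\beta'=\beta+\alpha$ and $s'=\beta\hat s/\beta'$. Then $s'$ satisfies (A4). It satisfies (A1)--(A3) by Step 1 and \eqref{eq.quantum}. This completes the proof of Proposition \ref{prop.step}.

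\section{Proof of the one-loop formula}\label{sec.loop}
In this section we prove Proposition \ref{prop.loop} by computing $\alpha$ in \eqref{eq.g}. The proof is divided into 4 steps. Momenta are measured in the Euclidean norm.

\textbf{Step 1.} We first describe the calculus of operators in the background $U^f$. A variation of a connection is written $U_{y,y+e_\mu}\mapsto e^{a_\mu(y)}U_{y,y+e_\mu}$. The eigenvalues of $\operatorname{ad}\mathsf T$ on $\gf^c$ are $i\cs$, where the \emph{charges} $\cs\in\{0,\pm1,\pm2\}$, counted with multiplicity, satisfy $\sum\cs^2=4N$.

Consider an operator constructed from $U^f$ in a gauge and translation covariant way. It preserves each charge, and there it has a kernel $e^{i\cs f(y_1y_2'-y_2y_1')/2}k_f(y'-y)$. Its \emph{symbol} $A(\theta,f)=A_0+fA_1+f^2A_2+\cdots$ is the Fourier transform of $k_f$. All symbols below are smooth in $(\theta,f)$, with bounds uniform in $s$, by (A1) and Cauchy's estimates. Expanding the phase shows that a product has the symbol
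\begin{equation}\label{eq.moyal}
A\star B=AB-\tfrac i2\cs f\{A,B\}+\cdots,\qquad\{A,B\}=\partial_1A\,\partial_2B-\partial_2A\,\partial_1B,
\end{equation}
where the term of order $f^j$ has $j$ derivatives on each factor.

Write $\theta=(\theta',\theta'')$ with $\theta''=(\theta_3,\theta_4)$. For fixed $\theta''$ we have an operator on $\Zb^2$, with trace per site $\Tr A=(2\pi)^{-2}\int\tr A\,\mathrm d\theta'$, summed over charges. For invertible $A$, let $\Ld A=\frac12\Tr\log A^*A$. This is the logarithm of the Fuglede--Kadison determinant, which is multiplicative \cite{FK52}. As in finite dimensions, it follows that $\Ld$ obeys the rules for block triangular matrices and Schur complements, and that $\Ld(1+AB)=\Ld(1+BA)$.

For positive $A$ we have $\Ld A=\int_0^\infty\Tr[(1+u)^{-1}-(A+u)^{-1}]\,\mathrm du$. Inverting $A+u$ order by order in \eqref{eq.moyal}, we see that $\Ld A$ has a Taylor expansion in $f$ with remainder $O(f^3)$. We denote the coefficient of $f^2$ by $\Ld_2A$. It is an integral over $(u,\theta')$ of a finite sum of traces of products
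\begin{equation}\label{eq.words}
(A_0+u)^{-1}X_1(A_0+u)^{-1}\cdots X_l(A_0+u)^{-1}.
\end{equation}
Each $X$ is a derivative of some order $i$ of some $A_j$. We give it the \emph{weight} $i+2j\geq1$; the weights in \eqref{eq.words} add up to $4$.

\textbf{Step 2.} Let $s$ be admissible. Let $\Hc$ be the Hessian of $\sum_xs\circ\tau_x$ at $U^f$, and $D$ the covariant derivative on $0$-forms. The symbol of $D$ is $\mathsf d=(e^{i\theta_\mu}-1)_\mu$, and that of $D^*D$ is $|\mathsf d|^2$. Since $U^f$ is critical, gauge invariance gives $\Hc D=0$.

Let $A$ be the symbol of $\Hc+DD^*$. By Lemma \ref{lem.coer}(b), $A_0\geq c|\theta|^2$ and $A_0=|\theta|^2+O(|\theta|^3)$ on $[-\pi,\pi]^4$. So for $\theta''\neq0$ and small $f$, both $\Hc+DD^*$ and $D^*D$ are positive and invertible. We claim that, uniformly in $s$,
\begin{equation}\label{eq.Gamma}
\Gamma_s(\theta''):=\tfrac12\Ld_2(\Hc+DD^*)-\Ld_2(D^*D)=-\frac{11N}{6\pi|\theta''|^2}+O\Big(\frac1{|\theta''|}\Big).
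\end{equation}

From $\Hc D=0$ we get $A\star\mathsf d=\mathsf d\star|\mathsf d|^2$. Its terms of first order in both $f$ and $\theta$ give
\[A_1(0)\,\theta=i\cs\{|\theta|^2,\theta\}=2i\cs\,(-\theta_2,\theta_1,0,0).\]
So $A_1(0)$ has eigenvalues $\pm2\cs,0,0$, whatever $s$ is.

We compare $A$ with the continuum symbol $|\theta|^2+fA_1(0)$. Put $\varrho^2=|\theta|^2+u$, and let $u\leq1$. In \eqref{eq.words}, a factor of weight $w$ is $O(\varrho^{2-w})$, and differs from its continuum version by $O(\varrho^{3-w})$. A resolvent is $O(\varrho^{-2})$, and differs from its continuum version by $O(\varrho^{-1})$. So the products differ by $O(\varrho^{-5})$, whose integral over $(u,\theta')$ is $O(1/|\theta''|)$. The regions $u>1$ and $\theta'\notin[-\pi,\pi]^2$ contribute $O(1)$. The same comparison applies to $D^*D$.

In the continuum, $|\theta'|^2$ is the symbol of the Landau Hamiltonian with field $B=\cs f$. Its heat trace per unit area is $B/(4\pi\sinh Bt)$. So the charge $\cs$ contributes to $\Gamma_s$ the coefficient of $f^2$, taken under the integral sign, in
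\[-\int_0^\infty\frac{\mathrm dt}t\,e^{-t|\theta''|^2}\frac B{4\pi\sinh Bt}\Big(\frac{2+2\cosh2Bt}2-1\Big).\]
Since $Bt\cosh(2Bt)/\sinh(Bt)=1+\frac{11}6B^2t^2+\cdots$, this coefficient is $-11\cs^2/(24\pi|\theta''|^2)$. Summing over the charges proves \eqref{eq.Gamma}.

Note that $(2\pi)^{-1}\cdot11N/6\pi=\bb$. By \eqref{eq.Gamma}, the limit
\begin{equation}\label{eq.gamma}
\gamma(s):=\lim_{\epsilon\to0}\bigg(\int_{|\theta''|>\epsilon}\Gamma_s(\theta'')\frac{\mathrm d\theta''}{(2\pi)^2}+\bb\log\frac1\epsilon\bigg),
\end{equation}
with $\theta''\in[-\pi,\pi]^2$, exists uniformly in $s$ and is bounded. For fixed $\epsilon$, \eqref{eq.quantum} shows that the integrals for $\bar s$ and $s'$ differ by $O(1/\beta)$. Hence $\gamma(\bar s)=\gamma(s')+o(1)$.

\textbf{Step 3.} We now express $\alpha$ through determinants. At the fine connection $U^{f/L^2}$, let $\Psi$ be the differential of the coordinate map $(V,Z,g)\mapsto U$. Both $\Psi$ and $\Psi^{-1}$ have finite range. Let $\Mc$ be the Hessian of the fine action in $Z$, so that $\Mc\geq c_L$ by Lemma \ref{lem.hess}. We regard these as operators on the coarse lattice, with finitely many components per site.

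Take $m=\lfloor(\log\beta)^3\rfloor$ and $f\in2\pi m^{-2}\Zb$. The integral in Step 2 of Section \ref{sec.conclude} has a uniformly convex exponent with an interior minimum. Its dimension and its third derivatives are bounded by powers of $m$. So Laplace's method applies, with relative error $O(m^C\beta^{-1/2})$. Comparing with \eqref{eq.step} and \eqref{eq.classical}, we get
\[g(f)=\ell_m(f)-\ell_m(0)+o(1),\qquad\ell_m(f):=m^{-4}\big(\tfrac12\log\det\Mc-\log|\det\Psi|\big),\]
where the determinants are taken on the torus. Approximating the logarithm by polynomials, and using the decay of the kernels, we see that $\ell_m(f)$ converges uniformly to $\int(\frac12\Ld\Mc-\Ld\Psi)\,\mathrm d\theta''/(2\pi)^2$. This limit and $g$ both have Taylor expansions with uniform remainder $O(f^3)$, and the allowed values of $f$ become dense. Therefore
\begin{equation}\label{eq.alpha}
\alpha=\int\big(\tfrac12\Ld_2\Mc-\Ld_2\Psi\big)\frac{\mathrm d\theta''}{(2\pi)^2}+o(1).
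\end{equation}

\textbf{Step 4.} Fix a coarse momentum $\theta''\neq0$ and small $f$. Let $\Hc,D$ be the operators of Step 2 for $s$ at $U^{f/L^2}$. Let $\bar\Hc,\bar D$ be those for $\bar s$ at $U^f$.

For an operator $K$ from fine $1$-forms to fine $0$-forms with $KD$ invertible, the quantity
\begin{equation}\label{eq.inv}
\tfrac12\Ld(\Hc+K^*K)-\Ld(KD)
\end{equation}
does not depend on $K$. Indeed, given $K_1$ and $K_2$, put $T=1+D(K_1D)^{-1}(K_2-K_1)$. Then $K_1T=K_2$ and $T^*\Hc T=\Hc$, while $\Ld T=\Ld(K_2D)-\Ld(K_1D)$.

One choice is $K=D^*$. For a second choice, write a fine $1$-form as $\Psi(b,z,\varphi)$, and map it to the $0$-form that equals $\bar D^*b$ at the block centers and $\varphi$ elsewhere. By gauge covariance of $\Bc_L$, the operator $KD$ is then triangular, with diagonal blocks $\bar D^*\bar D$ and a unitary.

Since the background is critical, $\Psi^*\Hc\Psi$ is the Hessian of the fine action in the coordinates $(b,z,\varphi)$. It vanishes on $\varphi$, and its $z$-block is $\Mc$. The Schur complement of $\Mc$ is $\bar\Hc$. To see this, take second differences in \eqref{eq.classical} along a finitely supported direction, with step $e^{-\sqrt m/12}$, and let $m\to\infty$; the third derivatives of both sides grow at most polynomially in $m$. For the second choice of $K$ we thus have
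\[\Ld(\Hc+K^*K)+2\Ld\Psi=\Ld(\bar\Hc+\bar D\bar D^*)+\Ld\Mc.\]

Now equate the two values of \eqref{eq.inv}, and take the coefficient of $f^2$. A coarse site of $\Zb^2$ contains $L^2$ fine sites, the fine field is $f/L^2$, and there are $L^2$ fine momenta $\vartheta$ with $L\vartheta\equiv\theta''$ modulo $2\pi$. We obtain the exact identity
\[\tfrac12\Ld_2\Mc-\Ld_2\Psi=L^{-2}\sum_{L\vartheta\equiv\theta''}\Gamma_s(\vartheta)-\Gamma_{\bar s}(\theta'').\]
Integrate over $|\theta''|>\epsilon$. The first term on the right becomes the integral of $\Gamma_s$ outside $L^2$ discs of radius $\epsilon/L$. Only the disc at the origin matters as $\epsilon\to0$. By \eqref{eq.gamma} and \eqref{eq.alpha},
\[\alpha=\lim_{\epsilon\to0}\Big[\Big(\gamma(s)-\bb\log\frac L\epsilon\Big)-\Big(\gamma(\bar s)-\bb\log\frac1\epsilon\Big)\Big]+o(1)=-\bb\log L+\gamma(s)-\gamma(s')+o(1).\]
This proves Proposition \ref{prop.loop}, and with it Theorems \ref{thm.main} and \ref{thm.gap}.

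\end{document}
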